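\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, fullpage}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ques}[prop]{Question}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cO{{\mathcal O}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\adj}{adj}

\title[Lengths of birational contractions]{On the lengths of birational contractions of singular varieties}
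\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Ionescu--Wi\'sniewski inequality bounds the length of a birational contraction of a smooth variety in terms of the dimension of its fibers and the codimension of its exceptional locus. We prove a sharp version for all klt pairs, in which a minimal log discrepancy takes the place of the codimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,B)$ be a complex klt pair and let $f: X \to Z$ be a projective birational morphism onto a normal variety such that $-(K_X+B)$ is $f$-nef. Write $a(v;X,B)$ for the log discrepancy of a prime divisor $v$ over $X$. For an irreducible component $E$ of the exceptional locus $\Exc(f)$, define
\[
d(E) = \dim E - \dim f(E)
\]
and
\[
\mu(E) = \min \{\, a(v;X,B) \mid \text{the center of $v$ on $Z$ is $f(E)$} \,\}.
\]
We are interested in the degrees of the rational curves in $E$ that are contracted by $f$.

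When $-(K_X+B)$ is $f$-ample, Kawamata \cite{Kaw91} showed that $E$ is covered by such curves $C$ with $-(K_X+B)\cdot C \leq 2d(E)$. The optimal form of Bend-and-Break, found recently in \cite{JLR25a}, allows one to replace $2d(E)$ by $d(E)+1$; see also \cite{FJLR26}. This is the right constant for a Mori fiber space, but a birational contraction should have shorter curves. Indeed, if $X$ is smooth and $B=0$, the argument of Ionescu \cite{Ion86} and Wi\'sniewski \cite{Wis91} gives curves with
\begin{equation} \label{eq:IW}
-K_X \cdot C \leq d(E) + 1 - \operatorname{codim} E.
\end{equation}
There are two obstacles to extending \eqref{eq:IW} to the varieties that occur in the minimal model program:
\begin{itemize}
\item its proof deforms curves in $X$, whereas every contracted curve may lie in the singular locus;
\item the statement itself fails, already for terminal threefolds (Example \ref{exam:francia}).
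\end{itemize}

\begin{ques} \label{ques:main}
What is the correct form of \eqref{eq:IW} for singular varieties? In particular, is the exceptional divisor of a divisorial contraction of a terminal $n$-fold covered by contracted rational curves with $-K_X\cdot C \leq n-1$?
\end{ques}

For $n=3$ the second question is answered in \cite[Proposition 7.2]{LT17} by means of Kawakita's classification. Toric contractions are studied in \cite{FS20}. We answer both questions in every dimension.

\begin{theo} \label{theo:main}
Let $(X,B)$ be a klt pair and let $f: X \to Z$ be a projective birational morphism onto a normal variety such that $-(K_X+B)$ is $f$-nef. Let $E$ be an irreducible component of $\Exc(f)$. Then every point of $E$ lies on a rational curve $C \subset E$ which is contracted by $f$ and satisfies
\begin{equation} \label{eq:main}
-(K_X+B)\cdot C \leq d(E) + 1 - \mu(E).
\end{equation}
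\end{theo}

\begin{rema}
If $X$ is smooth, $B=0$, and $E$ is a component of maximal dimension, then $\mu(E) = \operatorname{codim} E$ and we recover \eqref{eq:IW}. For every value of $d(E)$ there are both smooth and singular contractions for which \eqref{eq:main} cannot be improved; see Section \ref{sec:examples}.
\end{rema}

\begin{coro} \label{coro:canonical}
In the setting of Theorem \ref{theo:main}, suppose that $B=0$ and $\dim X = n$.
\begin{enumerate}
\item If $X$ is canonical, then $E$ is covered by contracted rational curves with $-K_X \cdot C \leq d(E) \leq n-1$.
\item If $X$ is terminal, $f$ is small, and $rK_X$ is Cartier for an integer $r \geq 1$, then $E$ is covered by contracted rational curves with $-K_X\cdot C \leq d(E) - 1/r$.
\end{enumerate}
\end{coro}

Since the left side of \eqref{eq:main} is nonnegative, Theorem \ref{theo:main} is also a quantitative refinement of the inequality $d(E) \geq \mu(E)-1$ for exceptional loci predicted by Shokurov \cite{Sho02}.

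\subsection{Discs in place of curves}

We never deform a contracted curve. Instead we produce the curve as a bubble in a limit of holomorphic discs that avoid both the singular locus and the exceptional locus. The argument has two parts.
\begin{enumerate}
\item We use the minimal model program to show that every arc on a klt variety which meets the smooth locus can be moved off the singular locus after a ramified reparametrization (Theorem \ref{theo:smoothing}). This yields a bubble through any point of $E$.
\item We count dimensions. The limiting discs carrying such a bubble at a marked point have codimension at most $d(E)+1$. On the other hand, this codimension is at least the degree of the bubble plus a log discrepancy.
\end{enumerate}
Our finite-dimensional spaces of arcs are adapted from Drinfeld \cite{Dri02}, and the relation between their dimensions and log discrepancies is that of \cite{ELM04}. A link between discrepancies and orbifold rational curves for isolated cone singularities appears in \cite{LZ25}. The starting point of (1) is the existence of free curves of higher genus in the smooth locus of a Fano variety, due to \cite{JLR25b}.

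Section \ref{sec:prelim} lists the results we quote and describes a degeneration to a cone. Section \ref{sec:arcs} constructs the spaces of arcs. Part (1) is carried out in Section \ref{sec:smoothing} and part (2) in Section \ref{sec:lengths}. Section \ref{sec:examples} contains the examples.

\section{Preliminaries} \label{sec:prelim}

Varieties are complex, irreducible and quasi-projective. Boundaries are effective $\bQ$-divisors. We follow \cite{KM98} for singularities of pairs, and we write $a(v;Y)$ for $a(v;Y,0)$.

\subsection{The minimal model program and free curves}

\begin{theo} \label{theo:mmp} \leavevmode
\begin{enumerate}
\item \textup{(\cite{BCHM})} Let $(Z,\Delta)$ be a klt pair and $D$ a Weil divisor on $Z$. There is a small projective birational morphism $Y \to Z$ from a $\bQ$-factorial klt variety on which the strict transform of $D$ is nef over $Z$.
\item \textup{(\cite[Theorem 1.8]{Bir12})} Let $Y$ be a $\bQ$-factorial klt variety and $X_0 \to Y$ a projective log resolution with reduced exceptional divisor $D$. There is a $(K_{X_0}+D)$-MMP over $Y$ which ends with $Y$. All the pairs occurring in it are $\bQ$-factorial and dlt.
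\end{enumerate}
\end{theo}

\begin{theo}[\cite{JLR25b}] \label{theo:free}
Let $S$ be a klt Fano variety. There is a smooth projective curve $C$, of some genus $g$, and a nonconstant morphism $C \to S^{\mathrm{sm}}$ such that every quotient of positive rank of $T_S|_C$ has slope at least $2g+1$.
\end{theo}

The slope condition is open and implies $H^1(C,T_S|_C(-c))=0$ for all $c \in C$. Thus a general deformation of the morphism sends a given point $c$ to a general point of $S$, and it avoids any given closed subset of codimension $\geq 2$.

\subsection{Cones}

A \emph{cone} is an affine variety $V$ whose coordinate ring is graded by $\bZ_{\geq 0}$, with degree zero part $\bC$. We write $\lambda \cdot p$ for the $\bG_m$-action. If $V$ is klt and the action is free in codimension one, then $\Proj \cO(V)$ is a klt Fano variety \cite[Proposition 42]{Kol04}.

A \emph{plt blow-up} of a klt variety $Y$ is a projective birational morphism $g: X \to Y$ whose exceptional locus is a prime $\bQ$-Cartier divisor $S$, with $-S$ ample over $Y$ and $(X,S)$ plt. Suppose that $Y$ is affine and $mK_Y \sim 0$ for some $m \geq 1$. Put $\mathfrak a_j = g_*\cO_X(-jS)$ and
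\[
\cY = \Spec \bigoplus_{j \in \bZ} \mathfrak a_j t^{-j}, \qquad Y_0 = \{t=0\} = \Spec \bigoplus_{j \geq 0} \mathfrak a_j/\mathfrak a_{j+1}.
\]
Here $t$ has degree $-1$. The variety $\cY$ is normal, $Y_0$ is integral, and $\cY \smallsetminus Y_0 = Y \times \bG_m$. The projection to $Y$ extends to a $\bG_m$-invariant morphism $\cY \to Y$. The next lemma is standard when $g(S)$ is a point; see \cite{LX20}.

\begin{lemm} \label{lemm:degeneration}
The varieties $\cY$ and $Y_0$ are klt, with $mK_{\cY} \sim 0$ and $mK_{Y_0} \sim 0$. A general fiber $V$ of $Y_0 \to g(S)$ is a klt cone of dimension $\geq 2$, and $V^{\mathrm{sm}} \subset \cY^{\mathrm{sm}}$.
\end{lemm}

\begin{proof}
Let $\omega$ generate $mK_Y$ and let $a = a(S;Y)$. Then $t^{-ma}\,\omega \otimes (dt/t)^m$ generates $m(K_{\cY}+Y_0)$. A $\bG_m$-invariant divisorial valuation has the form
\[
\textstyle \sum h_j t^j \mapsto \min_j \,(v(h_j) + jb),
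\]
where $v$ is trivial or a multiple of a divisorial valuation of $\bC(Y)$ \cite[Section 4]{BHJ17}. If it has a center on $\cY$, then $v$ has a center on $X$ and $0 \leq b \leq v(S)$. Its log discrepancy for $(\cY,Y_0)$ is
\[
a(v;Y) - ab = a(v;X,S) + a\,(v(S)-b).
\]
Since $(X,S)$ is plt, this is positive unless the valuation is a multiple of $\ord_{Y_0}$. Using an equivariant log resolution we see that $(\cY,Y_0)$ is plt. Hence $\cY$ is klt, and the principal divisor $Y_0$ is klt by adjunction. The assertions about $V$ follow from generic smoothness and generic flatness.
\end{proof}

\section{Families of arcs} \label{sec:arcs}

An \emph{arc} on a variety $Y$ is a holomorphic germ $\gamma: (\bC,z_0) \to Y$. Usually $z_0=0$. A \emph{disc} is a holomorphic map from an open disc in $\bC$ to $Y$.

\begin{defi}
A \emph{smoothing} of an arc $\gamma$ is a holomorphic germ $\varphi: (\bC^2,(z_0,0)) \to Y$ such that $\varphi(z,0) = \gamma(z)$ and $\varphi^{-1}(\Sing Y) \subset \{(z_0,0)\}$. If one exists we call $\gamma$ \emph{smoothable}. A holomorphic map from an open subset of $\bC$ is \emph{locally smoothable} if all of its germs are smoothable.
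\end{defi}

\subsection{Finite-dimensional models}

Let $Y$ be an affine klt variety of dimension $n$ with $mK_Y \sim 0$. A \emph{presentation} of $Y$ is a closed embedding $Y \subset \bA^n_x \times \bA^c_y$, $c \geq 1$, together with polynomials $F = (F_1,\dots,F_c)$ vanishing on $Y$ such that
\[
J = \det F_y, \qquad F_y = (\partial F_i/\partial y_j),
\]
is not identically zero on $Y$. Then $Y \smallsetminus V(J)$ is open in $V(F)$ and \'etale over $\bA^n$.

Suppose that $W \supset \Sing Y$ is closed and $\gamma$ is an arc not contained in $W$. There is a presentation with $W \subset V(J)$ and $J \circ \gamma \not\equiv 0$. Indeed, take one for which $J$ is nonzero at a point of $\gamma$ outside $W$, and multiply $F_1$ by a function vanishing on $W$ but not at this point.

Fix a presentation and a resolution $Y' \to Y$ which is an isomorphism outside $V(J)$, such that the preimage of $V(J)$ is a simple normal crossing divisor $D = \sum D_i$. Let $\omega$ generate $mK_Y$ and write
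\[
(dx_1 \wedge \dots \wedge dx_n)^m = h\,\omega .
\]
The regular function $h$ vanishes only inside $V(J)$. An arc $\gamma$ with $J\circ\gamma \not\equiv 0$ lifts to $Y'$. Its \emph{contact vector} $\nu = (\nu_i)$ records the intersection multiplicities of the lift with the $D_i$. We set
\[
A(\gamma) = \sum_i \nu_i \, a(D_i;Y), \qquad \rho(\gamma) = \frac{1}{m}\ord (h \circ \gamma).
\]
Both numbers depend only on $\nu$. As a section of $K_{Y'}+D$, the form $dx_1 \wedge \dots \wedge dx_n$ vanishes to order $a(D_i;Y) + \ord_{D_i}(h)/m$ along $D_i$. Therefore
\begin{equation} \label{eq:colength}
dx : \gamma^* T_{Y'}(-\log D) \longrightarrow \cO^{\oplus n} \quad \text{is injective of colength } A(\gamma) + \rho(\gamma).
\end{equation}
Fix an integer $r \geq 2$ such that $h$ divides $J^{r-1}$ and $a(D_i;Y) + \ord_{D_i}(h)/m \leq r \ord_{D_i} (J)$ for all $i$.

A \emph{multi-arc of degree $e$} is a holomorphic germ $\gamma = (x,y)$ with values in $Y$, defined along the roots of a monic polynomial $q(z)$ of degree $e$, such that $J \circ \gamma$ is $q$ times a unit. Its germs $\gamma_1,\dots,\gamma_p$ at the distinct roots are its \emph{branches}. Its \emph{type} $\tau$ is the list of their contact vectors. We put $\rho(\gamma) = \sum \rho(\gamma_j)$ and
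\[
[\gamma] = (q,\ x \bmod q^{r+1},\ y \bmod q^r).
\]
We represent residues by remainders, so that $[\gamma]$ is a point $(q,\bar x,\bar y)$ of a fixed affine space. By the choice of $r$ it determines $\rho(\gamma)$. For a fixed degree $e$, let $M$ be the set of all points $[\gamma]$, and let $M_\tau$ be the subset coming from multi-arcs of type $\tau$. Only finitely many types occur.

Every point of $M$ satisfies, near the roots of $q$, the conditions
\begin{equation} \label{eq:newton}
J(x,y) = q \cdot (\text{unit}), \qquad \adj(F_y)\,F(x,y) \equiv 0 \bmod q^{r+1}.
\end{equation}
These conditions imply $F(x,y) \equiv 0 \bmod q^r$. Taylor's formula then shows that they depend only on $x \bmod q^{r+1}$ and $y \bmod q^r$. They define a locally closed algebraic set $\widetilde M \supset M$. We need the following form of Tougeron's implicit function theorem.

\begin{lemm} \label{lemm:newton}
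Let $P$ be a reduced analytic germ, and let $q$ be a monic polynomial whose coefficients are holomorphic on $P$. Let $x,y$ be holomorphic germs on $\bC \times P$ along the roots of $q$ over the base point, satisfying \eqref{eq:newton} for each parameter. Then there is a holomorphic $y' \equiv y \bmod q^r$ with $F(x,y')=0$.

If $F(x,y)$ vanishes identically in $z$ at the base point, then $y'=y$ at every parameter where $F(x,y)$ vanishes identically in $z$.
\end{lemm}

\begin{proof}
By Weierstrass division, \eqref{eq:newton} holds with holomorphic quotients on $\bC \times P$. Substitute $y' = y + q^r v$ in $F(x,y')=0$, multiply by $\adj(F_y(x,y))$, and divide by $q^{r+1}$. We obtain an equivalent equation
\[
\frac{\adj(F_y)\,F(x,y)}{q^{r+1}} + (\text{unit})\cdot v + q^{r-1} Q(v) = 0,
\]
where $Q$ is a polynomial in $v$ with holomorphic coefficients and no terms of degree $\leq 1$. Since $q$ vanishes at the points in question, the implicit function theorem gives a locally unique solution. Uniqueness yields the last assertion.
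\end{proof}

\begin{lemm} \label{lemm:dimension}
Let $\gamma$ be a multi-arc of degree $e$ and type $\tau$. Then $M_\tau$ is constructible, and its closure has pure dimension
\[
n(r+1)e - \rho(\gamma) - \sum_{j=1}^p (A(\gamma_j) - 1).
\]
Requiring a specified branch to be located at $z=0$ lowers this dimension by one.
\end{lemm}

\begin{proof}
The projection $(q,\bar x,\bar y) \mapsto (q,\bar x)$ has finite fibers on $M$. To see this, fix a representative $x'$ of $\bar x$, and let $(x,y)$ be a multi-arc over $(q,\bar x)$. Lemma \ref{lemm:newton} gives $y' \equiv y \bmod q^r$ with $F(x',y')=0$ and $J(x',y') \not\equiv 0$. But the system $F(x',\cdot)=0$ has only finitely many nondegenerate solutions over a field of meromorphic germs.

The jets on $Y'$ of a fixed high order with a given contact vector form a smooth algebraic set. Its tangent vectors are represented by sections of the pullback of $T_{Y'}(-\log D)$. Let $e_j = \ord (J \circ \gamma_j)$. Since $A(\gamma_j)+\rho(\gamma_j) \leq re_j$, it follows from \eqref{eq:colength} that the map from this set of jets to $x \bmod z^{(r+1)e_j}$ has constant rank
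\[
n(r+1)e_j - A(\gamma_j) - \rho(\gamma_j).
\]
By the Chinese remainder theorem, $M_\tau$ is the image of the product of these sets of jets with the space of $p$ distinct roots. Adding up the dimensions gives both claims.
\end{proof}

\begin{lemm} \label{lemm:lift}
Let $\gamma$ be a multi-arc, and let $u=(q,\bar x,\bar y): P \to (\widetilde M,[\gamma])$ be a holomorphic map from a reduced analytic germ. Let $x,y$ be holomorphic germs on $\bC \times P$ which restrict to $\gamma$ at the base point and satisfy $x \equiv \bar x \bmod q^{r+1}$ and $y \equiv \bar y \bmod q^r$. Then there is a holomorphic family $\Gamma = (x,y')$ of multi-arcs on $Y$ with $[\Gamma] = u$. It agrees with $(x,y)$ at every parameter where $(x,y)$ already takes values in $Y$.

In particular, $M$ is Zariski open in $\widetilde M$, and $\rho$ is locally constant on $M$.
\end{lemm}

\begin{proof}
Lemma \ref{lemm:newton} gives a family with values in $V(F)$. On small circles around the roots its members are close to $\gamma$, so they take values in the open subset $Y \smallsetminus V(J)$ there. By the identity theorem they take values in $Y$.

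Now let $P = (\widetilde M,[\gamma])$. Take $x = \bar x + q^{r+1}\xi(z)$ and $y = \bar y + q^r \eta(z)$, where $\xi,\eta$ are the quotients belonging to $\gamma$. We see that the constructible set $M$ is open in $\widetilde M$ for the Euclidean topology, hence for the Zariski topology. The claim about $\rho$ follows from Rouch\'e's theorem.
\end{proof}

\subsection{Smoothable arcs}

Let $W \subset Y$ be closed of codimension $\geq 2$, with $\Sing Y \subset W \subset V(J)$. Let $M^W \subset M$ be the open set where no root of $q$ is mapped to $W$, and let $N$ be its closure in $M$.

\begin{prop} \label{prop:N}
The set $N$ does not depend on $W$. Near a point $[\gamma] \in N$ it has pure dimension $n(r+1)e - \rho(\gamma)$. We have $[\gamma] \in N$ if and only if every branch of $\gamma$ has a smoothing which meets $W$ at most at its center.
\end{prop}

\begin{proof}
Let $M^\circ$ be the union of those $M_\tau$ for which every branch meets $D$ with total multiplicity one, on a component that is not exceptional over $Y$. Such a branch has $A=1$, and a general one avoids $W$. Conversely, a small general translation in local coordinates makes any arc in $Y^{\mathrm{sm}}$ meet $V(J)_{\mathrm{red}}$ transversally at general points. Hence $N$ is the closure of $M^\circ$, and Lemma \ref{lemm:dimension} gives its dimension.

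Smoothings of the branches give points of $M^W$ converging to $[\gamma]$. Conversely, suppose $[\gamma] \in N$. Choose a holomorphic germ $(\bC,0) \to (N,[\gamma])$ which sends the punctured germ into $M^W$, and apply Lemma \ref{lemm:lift}.
\end{proof}

\begin{coro} \label{coro:smoothable}
Let $Y$ be a klt variety.
\begin{enumerate}
\item Let $W \subset Y$ be closed of codimension $\geq 2$. A smoothable arc not contained in $W$ has a smoothing which meets $W$ at most at its center.
\item A locally uniform limit of locally smoothable discs is locally smoothable, unless it is contained in $\Sing Y$.
\item If a presentation is given and $\gamma$ is a smoothable arc not contained in $V(J)$, then $\rho(\gamma) \in \bZ$. If moreover $\gamma(0) \in V(J)$, then $A(\gamma) \geq 1$.
\end{enumerate}
\end{coro}

\begin{proof}
The first two statements are local on $Y$, and they follow from Proposition \ref{prop:N} for a suitable presentation. On $Y^{\mathrm{sm}}$ the function $h$ is locally a unit times an $m$th power. Applying Rouch\'e's theorem to a smoothing, we get $\rho(\gamma) \in \bZ$. Then $A(\gamma) \in \bZ$ by \eqref{eq:colength}. If $\gamma(0) \in V(J)$, then $A(\gamma)>0$ because $Y$ is klt.
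\end{proof}

\begin{defi}
Let $k \geq 1$. A prime divisor $S$ over a klt variety $Y$ is \emph{$k$-smoothable} if every arc meeting $S$ with multiplicity $k$ at a general point has smoothable image in $Y$.
\end{defi}

\begin{lemm} \label{lemm:divisors}
Let $X \to Y$ be a birational morphism from a smooth variety to a klt variety.
\begin{enumerate}
\item Let $S \subset X$ be a prime divisor and $\Sigma \subset S$ a Zariski dense subset. If every arc meeting $S$ with multiplicity $k$ at a point of $\Sigma$ has smoothable image, then $S$ is $k$-smoothable.
\item Let $\gamma$ be an arc on $X$. Suppose that near $\gamma(0)$ the preimage of $\Sing Y$ lies in a simple normal crossing divisor with $k$-smoothable components, and that $\gamma$ meets each component with finite multiplicity divisible by $k$. Then $\gamma$ has smoothable image.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Shrink $Y$ and choose a presentation. The arcs meeting $S$ with multiplicity $k$ at general points all have the same degree $e$. Their jets of a fixed high order form an irreducible variety, which maps to $M$. A Zariski dense subset is mapped into the closed set $N$, so the whole variety is.

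(2) Take coordinates that include equations of the components. Along $\gamma$ each of these equations has the form $z^{kl}\cdot(\text{unit})$. Replace $z^{kl}$ by $\prod_{j=1}^l (z-c_j)^k$, with all the constants small and distinct. The resulting disc meets the divisor only at smooth points, with multiplicity $k$. Its germ at such a point is a limit of arcs of the same kind centered at general points of the divisor. Now apply Corollary \ref{coro:smoothable}(2) twice.
\end{proof}

\section{Smoothing arcs} \label{sec:smoothing}

This section supplies the families of discs that we need.

\begin{theo} \label{theo:smoothing}
Let $Y$ be a klt variety and let $\gamma$ be an arc not contained in $\Sing Y$. Then $\gamma(z^k)$ is smoothable for some $k \geq 1$.
\end{theo}

There is nothing to prove when $\dim Y \leq 1$. Throughout the section we fix $n \geq 2$ and assume the theorem in dimensions less than $n$. We treat cones first, then plt blow-ups, and finally the general case.

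\subsection{Affine lines in cones}

\begin{prop} \label{prop:cone}
Let $V$ be a klt cone with $2 \leq \dim V \leq n$. For a general point $p \in V$ there are an integer $k \geq 1$ and a locally smoothable morphism $\psi: \bA^1 \to V$ such that
\[
\lim_{w \to \infty} w^{-k} \cdot \psi(w) = p.
\]
\end{prop}

\begin{proof}
Let $l = \dim V$, let $o$ be the vertex, and embed $V$ by homogeneous coordinates of degrees $\delta_j>0$. Give $\bA^2$ the weights $(1,1)$. The action on $V \times \bA^2$ is free in codimension one, so $S = \Proj \cO(V \times \bA^2)$ is a klt Fano variety. The open subset
\[
S^\circ = \big((V^{\mathrm{sm}} \smallsetminus \{o\}) \times (\bA^2 \smallsetminus \{0\})\big)/\bG_m
\]
has complement of codimension $\geq 2$. Theorem \ref{theo:free} gives a morphism $C \to S^\circ$ sending a point $c$ to a general point. It determines a line bundle $L$ on $C$ and a section $\sigma$ of the associated bundle with fiber $V$. For a suitable trivialization of $L$ near $c$ we have $\sigma(c) = p$.

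Let $\cE$ be the pullback by $\sigma$ of the relative tangent bundle. Its quotient by the Euler vector field is a quotient of $T_S|_C$ of rank $l-1$. Hence
\[
\chi(\cE(-c)) = \deg \cE - lg \geq (l-1)(2g+1) - lg > 0.
\]
The sections with value $p$ at $c$ form a closed subscheme of the vector space $\bigoplus_j H^0(C,L^{\delta_j})$. By deformation theory it contains an irreducible curve through $\sigma$. All but finitely many points of this curve are sections avoiding $\Sing V$. Let $s$ be a local parameter at one of its places at infinity, and let $z$ be a local coordinate on $C$ at $c$. We obtain
\[
\Phi_j(z,s) = p_j + \sum_{i \geq 1} c_{ij}(s) z^i,
\]
where $\Phi$ takes values in $V^{\mathrm{sm}}$ for $s \neq 0$, some $c_{ij}$ has a pole, and $s^b \Phi$ is holomorphic for some $b$.

We now rescale, as in Zalcman's lemma \cite{Zal75}. Let $\alpha = \max_{i,j} (-\ord (c_{ij})/i) > 0$. After replacing $s$ by a power, $\alpha$ is an integer. Then $\Phi(s^\alpha w,s)$ is holomorphic near $\bC \times \{0\}$. Its restriction $\psi_0$ to $s=0$ is a nonconstant polynomial map with $\psi_0(0)=p$. Since $p$ is a smooth point, $\Phi(s^\alpha w,s)$ is a smoothing of every germ of $\psi_0$.

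Let $\kappa = \max_j \deg (\psi_{0,j})/\delta_j > 0$. Choose $i \geq 1$ such that $k = i\kappa$ is an integer, and set
\[
\psi(w) = w^k \cdot \psi_0(w^{-i}).
\]
This is a polynomial map with the required limit. It is smoothable at every $w \neq 0$, and $\psi(0) \neq o$.

Choose a homogeneous function $\ell$ of positive degree with $\ell(\psi(0))=1$. The action map $\bG_m \times \{\ell=1\} \to V$ is \'etale, so the components of $\{\ell=1\}$ are klt of dimension $l-1<n$. By the inductive hypothesis, $\psi(w^{k'})$ is smoothable at $w=0$ for some $k'$. Replace $\psi(w)$ by $\psi(w^{k'})$ and $k$ by $kk'$.
\end{proof}

\subsection{Plt blow-ups}

\begin{prop} \label{prop:plt}
Let $g: X \to Y$ be a plt blow-up of a klt variety of dimension $n$. Then its exceptional divisor $S$ is $k$-smoothable for some $k$.
\end{prop}

\begin{proof}
We may assume that $Y$ is affine and $mK_Y \sim 0$. We use the notation of Lemma \ref{lemm:degeneration}.

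\medskip\noindent\textbf{Step 1: coordinates.}
Choose generators $t$ and $u_j = h_j t^{-\delta_j}$ of $\cO(\cY)$, with $\delta_j \geq 0$ and $h_j \in \mathfrak a_{\delta_j}$, such that $u_1,\dots,u_n$ are algebraically independent on $Y_0$. The map $(t,u_1,\dots,u_n)$ is \'etale at the generic point of $Y_0$. Hence $\cY$ has a presentation with these $x$-coordinates and with homogeneous equations, such that $J$ is not identically zero on $Y_0$. Setting $t=0$ gives a presentation of $Y_0$. Fix resolutions of both varieties as in Section \ref{sec:arcs}.

By adjunction, the two definitions of $\rho$ agree for arcs in $Y_0$. Suppose that such an arc is centered in $V(J)$, is not contained in $V(J)$, and is smoothable in $\cY$. Then $\rho \in \bZ$ by Corollary \ref{coro:smoothable}(3). Applying \eqref{eq:colength} to the klt variety $Y_0$, we find that
\begin{equation} \label{eq:Aone}
A \geq 1, \quad \text{where $A$ is computed on $Y_0$.}
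\end{equation}

\medskip\noindent\textbf{Step 2: an upper bound on $Y_0$.}
Let $H_k$ be the algebraic set of morphisms $\psi: \bA^1 \to Y_0$ for which $\psi(\infty) := \lim w^{-k}\cdot\psi(w)$ exists and lies outside $V(J)$. The first $n$ coordinates of $\psi$ form an element of
\[
\Xi = \bigoplus_{j=1}^n H^0(\bP^1,\cO(k\delta_j)).
\]
By Noetherian induction, partition $H_k$ into finitely many smooth locally closed subvarieties $T$ with the following property. The universal map lifts to a morphism from $T \times \bA^1$ to the resolution of $Y_0$, and the zero locus of $J$, with its reduced structure, is finite \'etale over $T$. In particular the type is constant on $T$. Call $T$ \emph{dominant} if $\psi \mapsto \psi(\infty)$ maps $T$ dominantly to $Y_0$. We claim that a dominant $T$ satisfies
\begin{equation} \label{eq:upper}
\dim T \leq \dim \Xi - \sum_i \big(A(\psi_i) + \rho(\psi_i) - 1\big),
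\end{equation}
where the $\psi_i$ are the germs of a member of $T$ at the zeros $w_i$ of $J$.

Take a general $\psi \in T$. Let $\cE \subset \bigoplus_{j=1}^n \cO(k\delta_j)$ be the subsheaf which is the whole sheaf away from the $w_i$, and which at $w_i$ is generated by the image of \eqref{eq:colength} and by $\partial \psi/\partial w$. The vector field $\partial\psi/\partial w$ is not logarithmic at $w_i$, but its product with $w-w_i$ is. So $\cE$ has colength $A(\psi_i)+\rho(\psi_i)-1$ there. Since the contact orders are constant on $T$, the tangent space of $T$ at $\psi$ injects into $H^0(\cE)$. By dominance these sections generate $\cE$ at $\infty$. Thus $H^1(\cE)=0$, and Riemann--Roch gives \eqref{eq:upper}.

\medskip\noindent\textbf{Step 3: the choice of $k$.}
Remove from $Y_0$ the set $V(J)$ and the closures of the images of all non-dominant $T$, for all $k$. Let $\Sigma_k$ be the set of remaining points of the form $\psi(\infty)$, where $\psi \in H_k$ is locally smoothable in $\cY$. Apply Proposition \ref{prop:cone} to the general fibers of $Y_0 \to g(S)$. By Lemma \ref{lemm:degeneration}, it shows that $\bigcup_k \Sigma_k$ is not contained in a countable union of proper subvarieties. Fix $k$ such that $\Sigma_k$ is Zariski dense.

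Let $\gamma$ be the image in $Y$ of an arc meeting $S$ with multiplicity $k$ at a smooth point of $X$. Then $h_j \circ \gamma = z^{k\delta_j} b_j(z)$ with $b_j$ holomorphic. So $\gamma$ lifts to the arc
\[
\tilde\gamma(z) = (t,u) = (z^k, b(z))
\]
on $\cY$. The $\bG_m$-orbit of $p = \tilde\gamma(0) \in Y_0$ corresponds to the center of the arc on $S = \Proj \cO(Y_0)$, and rescaling $z$ moves $p$ through this orbit. By Lemma \ref{lemm:divisors}(1) it suffices to show that $\gamma$ is smoothable when $p \in \Sigma_k$. Let $\psi$ be as in the definition of $\Sigma_k$, with $\psi(\infty)=p$, and let $\xi^0 \in \Xi$ consist of its first $n$ coordinates.

\medskip\noindent\textbf{Step 4: gluing.}
Blow up the origin in the $(z,s)$-plane. We use the inner chart $(w,s)$, where $z = sw$, and the outer chart $(z,\sigma)$, where $\sigma = 1/w$. For $\xi \in \Xi$ near $\xi^0$ we prescribe $x$-coordinates on $\cY$ by
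\begin{align}
t &= s^k, & u_j &= \xi_j(w) + w^{k\delta_j}\,(b_j(sw) - p_j) && \text{in the inner chart}, \label{eq:inner} \\
t &= z^k, & u_j &= \sigma^{k\delta_j}\xi_j(1/\sigma) + b_j(z) - p_j && \text{in the outer chart}, \label{eq:outer}
\end{align}
for $1 \leq j \leq n$. The two formulas differ by the action of $w^{-k} \in \bG_m$. For $\xi = \xi^0$, they restrict on the exceptional curve to the $x$-coordinates of $\psi(w)$ and of $w^{-k}\cdot\psi(w)$.

Remove from the exceptional curve small discs around the zeros of $J \circ \psi$. Near the remaining compact set, the implicit function theorem extends $\psi$ uniquely to maps to $\cY \smallsetminus V(J)$ with the $x$-coordinates \eqref{eq:inner} and \eqref{eq:outer}. These maps depend holomorphically on $\xi$. For $\sigma=0$ and $\xi = \xi^0$ we obtain $\tilde\gamma$.

To fill in the discs, regard $\psi$ as a multi-arc on $\cY$, of degree $e$ say. Let $N$ be the set in Proposition \ref{prop:N} for $\cY$, so that $[\psi] \in N$. Let
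\[
\cZ \subset \bC \times \Xi \times N
\]
be the reduced analytic germ at $\zeta^0 = (0,\xi^0,[\psi])$ consisting of the triples $(s,\xi,(q,\bar x,\bar y))$ such that \eqref{eq:inner} is congruent to $\bar x$ modulo $q^{r+1}$. This imposes $(n+1)(r+1)e$ equations. By Proposition \ref{prop:N},
\begin{equation} \label{eq:lower}
\dim \cZ \geq 1 + \dim \Xi - \rho(\psi).
\end{equation}
Lemma \ref{lemm:lift} gives a family over $\cZ$ of multi-arcs with the $x$-coordinates \eqref{eq:inner}, and all their branches are smoothable in $\cY$. By uniqueness in the implicit function theorem, they agree with the previous maps on annuli around the zeros of $J \circ \psi$. Thus the two constructions glue.

\medskip\noindent\textbf{Step 5: conclusion.}
A point of $\cZ$ with $s=0$ gives a morphism $\psi' \in H_k$ near $\psi$, and it is determined by $\psi'$. Since $\psi(\infty) \in \Sigma_k$, the morphism $\psi'$ lies in a dominant $T$. It is locally smoothable in $\cY$, and $\rho(\psi') = \rho(\psi)$. By \eqref{eq:Aone} and \eqref{eq:upper},
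\[
\dim (\cZ \cap \{s=0\}) \leq \dim \Xi - \rho(\psi).
\]
Comparing with \eqref{eq:lower}, we find points $\zeta \in \cZ$ with $s \neq 0$ converging to $\zeta^0$.

For such a $\zeta$, compose the glued maps with the invariant projection $\cY \to Y$. We obtain a disc $\gamma_\zeta: \{|z|<\epsilon\} \to Y$, with $\epsilon$ independent of $\zeta$. It is locally smoothable, because its local lifts are locally smoothable and lie in $\cY \smallsetminus Y_0 = Y \times \bG_m$. By \eqref{eq:outer}, the discs $\gamma_\zeta$ converge to $\gamma$ on the circle $|z| = \epsilon/2$. By the maximum principle they converge inside it as well. Corollary \ref{coro:smoothable}(2) shows that $\gamma$ is smoothable.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{theo:smoothing}]
Let $\dim Y = n$. By Corollary \ref{coro:smoothable}(1) we may replace $Y$ by a small $\bQ$-factorial model. Choose a projective log resolution $X_0 \to Y$ which is an isomorphism over $Y^{\mathrm{sm}}$, such that the preimage of $\Sing Y$ is the exceptional divisor. By Lemma \ref{lemm:divisors}(2), a $k$-smoothable divisor is also $kl$-smoothable for every $l \geq 1$, and it suffices to show that each exceptional prime divisor is $k$-smoothable for some $k$.

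The MMP of Theorem \ref{theo:mmp}(2) contracts all of these divisors. We argue by descending induction on the order in which they are contracted. Let $g: X \to X_1$ be a step contracting a divisor $S$. Let $D$ be the reduced exceptional divisor of $X_1 \to Y$, and let $D_X$ be its strict transform on $X$. We may assume that all components of $D$ are $k$-smoothable over $Y$.

Choose an affine open set $U \subset X_1$ meeting $g(S)$ on which $lD$ is the divisor of a regular function $\ell$, for some $l \geq 1$. Let $\pi: U' \to U$ and $\pi_X: X' \to g^{-1}(U)$ be the normalizations in the field obtained by adjoining a $kl$th root of $\ell$. These covers have ramification index $k$ along $D$ and $D_X$. Let $S'$ be the reduced preimage of $S$. Then
\[
K_{U'} = \pi^*\big(K_{X_1} + (1-\tfrac1k) D\big), \qquad K_{X'} + S' = \pi_X^*\big(K_X + S + (1-\tfrac1k) D_X\big).
\]
So $U'$ is klt and $(X',S')$ is plt \cite[Proposition 5.20]{KM98}. In particular the components of $S'$ are disjoint. Their images in $U'$ are also disjoint, because $S'$ is a union of fibers and the fibers are connected. Finally $\pi_X^* S = \varepsilon S'$, where $\varepsilon$ is the ramification index. After shrinking $U'$, the morphism $X' \to U'$ is therefore a plt blow-up. By Proposition \ref{prop:plt}, $S'$ is $k'$-smoothable over $U'$ for some $k'$.

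Let $\gamma$ be an arc meeting $S$ with multiplicity $\varepsilon k'$ at a general point. It lifts to an arc meeting $S'$ with multiplicity $k'$. Let $W \subset X_1$ be the union of $\Sing X_1$, of $\Sing D$, and of those components of the preimage of $\Sing Y$ which are not contained in $D$. It has codimension $\geq 2$. By Corollary \ref{coro:smoothable}(1), the image of the lifted arc in $U'$ has a smoothing $\varphi$ which meets $\pi^{-1}(W)$ at most at the origin.

For small $s \neq 0$, the disc $\pi \circ \varphi(\cdot,s)$ meets the preimage of $\Sing Y$ only at points of $D$ where $X_1$ and $D$ are smooth. The multiplicities are divisible by $k$, since the pullback of $\ell$ is a $kl$th power. By Lemma \ref{lemm:divisors}(2), the images of these discs in $Y$ are locally smoothable. By Corollary \ref{coro:smoothable}(2), the image of $\gamma$ is smoothable. Thus $S$ is $\varepsilon k'$-smoothable over $Y$.
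\end{proof}

\section{Lengths of contractions} \label{sec:lengths}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Write $d = d(E)$ and $\mu = \mu(E)$, and let $H$ be an $f$-ample Cartier divisor.

\medskip\noindent\textbf{Step 1: reductions.}
For $b \geq 1$, let $E_b$ be the union of the contracted rational curves $C \subset E$ which satisfy \eqref{eq:main} and $H \cdot C \leq b$. Since $H$ and $-(K_X+B)$ are $f$-nef, each component of a limit of such curves is again such a curve. By properness of the relative Chow variety, $E_b$ is Zariski closed. It therefore suffices to show that every point of a dense open subset of $E$ lies in some $E_b$, for then one of the $E_b$ equals $E$.

In particular we may replace $Z$ by an affine open set meeting $f(E)$. Take a log resolution of $(X,B)$ on which the preimage of $f(E)$ is part of the simple normal crossing divisor. Shrink $Z$ so that all components of this preimage dominate $f(E)$. Then
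\begin{equation} \label{eq:mu}
a(v;X,B) \geq \mu \quad \text{whenever the center of $v$ on $Z$ is contained in $f(E)$.}
\end{equation}
Fix a point $x \in E$ which lies on no other component of $\Exc(f)$, and near which the fibers of $f|_E$ have dimension $d$.

\medskip\noindent\textbf{Step 2: the opposite model.}
By the basepoint-free theorem, $-(K_X+B)$ is semiample. Adding a general member of its $\bQ$-linear system to $B$ and pushing forward gives a klt boundary on $Z$. By Theorem \ref{theo:mmp}(1) there is a small morphism $Y \to Z$ from a $\bQ$-factorial klt variety such that $-H_Y$ is nef over $Z$. Here $H_Y$ denotes the birational transform of $H$, and $B_Y$ will denote that of $B$. After taking a multiple, $H$ is very ample and $H_Y$ is Cartier.

Let $W \subset Y$ be the union of $\Sing Y$, the exceptional locus of $Y \to Z$, and the preimage of $f(\Exc(f))$. It has codimension $\geq 2$, and $Y \dashrightarrow X$ is an open immersion outside $W$. The sections of $H$ extend to sections of $H_Y$. Let $\mathfrak b$ be their base ideal, so that $V(\mathfrak b) \subset W$. The closure $G \subset Y \times_Z X$ of the graph is the blow-up of $\mathfrak b$. Its exceptional Cartier divisor $\Delta$ satisfies
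\[
-\Delta \sim \pi_X^* H - \pi_Y^* H_Y, \qquad \pi_X(\Delta) \subset \Exc(f).
\]
Take a contracted curve through $x$ and a complete curve in $G$ mapping onto it. The latter has negative intersection with $\Delta$, so it lies in $\Delta$. Hence there is a point $(y,x) \in \Delta$.

\medskip\noindent\textbf{Step 3: a family of discs.}
Choose an arc $\beta$ on $G$ centered at $(y,x)$ and not contained in $\pi_Y^{-1}(W)$. By Theorem \ref{theo:smoothing} and Corollary \ref{coro:smoothable}(1), there are $k \geq 1$ and a germ $\varphi:(\bC^2,0) \to Y$ with
\[
\varphi(0,s) = \pi_Y(\beta(s^k)), \qquad \varphi^{-1}(W) = \{0\}.
\]
We now exchange the roles of the variables and consider the discs $\varphi_s = \varphi(\cdot,s)$. Put $\gamma = \varphi_0$.

Replace $Y$ by an affine neighborhood of $y$ on which a multiple of $K_Y$ is trivial. Choose a presentation with $W \subset V(J)$ and $J \circ \gamma \not\equiv 0$. Choose the resolution $Y' \to Y$ of Section \ref{sec:arcs} so that it dominates $G$ and so that the preimage of $f(E)$ is a union of divisors $D_i$. Let $e$ be the degree of $\gamma$. By Proposition \ref{prop:N}, $[\gamma]$ lies in $N$, and near this point $N$ has pure dimension
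\[
\delta = n(r+1)e - \rho(\gamma), \qquad n = \dim Y.
\]
By Weierstrass preparation and division, $[\varphi_s] = (q_s,\bar x_s,\bar y_s)$ is holomorphic in $s$, and
\[
\varphi = (\bar x_s + q_s^{r+1}\xi,\ \bar y_s + q_s^r \eta)
\]
with $\xi,\eta$ holomorphic in $(z,s)$. Apply Lemma \ref{lemm:lift} to $(\bar x + q^{r+1}\xi,\ \bar y + q^r\eta)$, where $u = (q,\bar x,\bar y)$ varies in $N$. We obtain a holomorphic family of discs $\Gamma_{u,s}$ on $Y$, parametrized by a neighborhood of $([\gamma],0)$ in $N \times \bC$, such that
\[
[\Gamma_{u,s}] = u, \qquad \Gamma_{[\varphi_s],s} = \varphi_s.
\]
All of these discs are locally smoothable, and those with $u \in M^W$ avoid $W$.

\medskip\noindent\textbf{Step 4: the dimension count.}
For $u \in M^W$, regard $\Gamma_{u,s}(0)$ as a point of $G$. Let $\cG \subset N \times \bC \times G$ be the closure of the graph of this evaluation map. It is an analytic set of pure dimension $\delta+1$. It contains the points $([\varphi_s],s,\beta(s^k))$ for $s \neq 0$, and hence their limit $([\gamma],0,(y,x))$. We work in an arbitrarily small neighborhood of this limit.

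The preimage $\cG_\Delta \subset \cG$ of the Cartier divisor $\Delta$ is nonempty, so it has dimension $\geq \delta$. A fiber of $\cG_\Delta \to N \times \bC$ embeds in a fiber of $f|_E$ near $x$. Thus the fibers of $\cG_\Delta \to N$ have dimension $\leq d+1$. It follows that the image of this map is not contained in a finite union of subvarieties of dimension less than $\delta-d-1$.

At each point of $\cG_\Delta$, the multi-arc $\Gamma_{u,s}$ has a branch $\gamma'$ located at $z=0$. Its other branches have $A \geq 1$ by Corollary \ref{coro:smoothable}(3). By Lemma \ref{lemm:dimension}, $u$ lies in a constructible set of dimension at most $\delta - A(\gamma')$, and only finitely many such sets occur. Consequently there is a point $(u,s,(y',x')) \in \cG_\Delta$ at which
\begin{equation} \label{eq:key}
A(\gamma') \leq d+1.
\end{equation}
Here $x' \in E$ can be taken as close to $x$ as we wish.

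\medskip\noindent\textbf{Step 5: the bubble.}
Choose an arc on $\cG$ centered at this point, with parameter $\sigma$, which lies over $M^W$ for $\sigma \neq 0$. It gives a germ $\varphi'(z,\sigma)$ with $\varphi'(z,0) = \gamma'(z)$ and $\varphi'^{-1}(W) = \{0\}$, such that $\varphi'(0,\sigma)$ tends to $(y',x')$ in $G$.

Let $T \to (\bC^2,0)$ be a sequence of point blow-ups such that $\varphi'$ lifts to a holomorphic map $T \to Y'$. Write
\[
\operatorname{div}(\sigma) = T_0 + \sum m_j R_j,
\]
where $T_0$ is the strict transform of $\{\sigma=0\}$, the $R_j \cong \bP^1$ are the exceptional curves, and $m_j \geq 1$. Let $R$ be the pushforward of $\sum m_j R_j$ to $X$. It is an effective cycle of rational curves contracted by $f$.

Let $\Theta$ be a $\bQ$-divisor on $Y'$ supported over $W$. Its pullback to $T$ is supported on the compact curves $R_j$, so it has intersection number zero with $\operatorname{div}(\sigma)$. Therefore
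\begin{equation} \label{eq:bubble}
\ord_{\gamma'} \Theta = - \Theta \cdot \sum m_j R_j.
\end{equation}

First let $\Theta$ be the pullback of $\Delta$. Then \eqref{eq:bubble} gives $H \cdot R = \ord_{\gamma'} \mathfrak b$. Choosing $l$ with $J^l \in \mathfrak b$, we get
\[
0 < H \cdot R \leq le.
\]
In particular $R \neq 0$. The image of $\bigcup R_j$ in $X$ is connected and contains $x'$. So some component $C$ of $R$ passes through $x'$, and $C$ lies in $E$.

Next let
\[
\Theta = \sum_i \big(a(D_i;X,B) - a(D_i;Y,B_Y)\big) D_i.
\]
This divisor is supported over $W$, and it is the pullback of $K_Y+B_Y$ minus the pullback of $K_X+B$. So \eqref{eq:bubble} gives $\ord_{\gamma'}\Theta = (K_X+B)\cdot R$. Let $\nu$ be the contact vector of $\gamma'$. Since $B_Y \geq 0$, it follows from \eqref{eq:key} that
\[
-(K_X+B)\cdot R + \sum_i \nu_i\, a(D_i;X,B) = \sum_i \nu_i\, a(D_i;Y,B_Y) \leq A(\gamma') \leq d+1.
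\]
All the $a(D_i;X,B)$ are positive. The center of $\gamma'$ lies over $f(x') \in f(E)$, so $\nu_i \geq 1$ for some $D_i$ lying over $f(E)$. By \eqref{eq:mu}, the sum on the left is at least $\mu$. As $-(K_X+B)$ is $f$-nef, we conclude that
\[
-(K_X+B)\cdot C \leq -(K_X+B)\cdot R \leq d+1-\mu.
\]
Thus $x' \in E_{le}$. The integer $le$ does not depend on $x'$, and $E_{le}$ is closed. Hence $x \in E_{le}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:canonical}]
If $X$ is canonical, then $\mu(E) \geq 1$. If $f$ is small, then every divisor whose center on $Z$ is $f(E)$ is exceptional over $X$. If in addition $X$ is terminal and $rK_X$ is Cartier, this gives $\mu(E) \geq 1+1/r$.
\end{proof}

\section{Examples} \label{sec:examples}

In each of the following examples, equality holds in \eqref{eq:main} for the contracted curves of least degree.

\begin{exam}
Let $X$ be the total space of $\cO_{\bP^d}(-1)^{\oplus c}$, where $1 \leq c \leq d+1$, and let $f$ contract the zero section $E$. Then $\mu(E) = c$, and a line $C \subset E$ has $-K_X \cdot C = d+1-c$.
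\end{exam}

\begin{exam}
Let $f: X \to \bA^{d+1}$ be the blow-up of the origin, and let $B = bE$ for a rational number $0 \leq b<1$. Then $\mu(E) = 1-b$, and a line $C \subset E$ has $-(K_X+B)\cdot C = d+b$. So no constant smaller than $d(E)+1$ works for all klt pairs.
\end{exam}

\begin{exam} \label{exam:francia}
Let $\bG_m$ act on $\bA^{d+1} \times \bA^{d+1}$ with weights $(1,\dots,1,2)$ on the first factor and $(-1,\dots,-1)$ on the second. Put
\[
X = \big((\bA^{d+1} \smallsetminus \{0\}) \times \bA^{d+1}\big)/\bG_m,
\]
and let $f$ be the morphism to the affine quotient. Then $X$ has dimension $2d+1$. It has a single singular point, which is terminal of type $\frac12(1,\dots,1)$. The exceptional locus is $E = \bP(1,\dots,1,2)$, of dimension $d$, and $-K_X|_E = \cO(1)$.

The curves of least degree in $E$ have $-K_X \cdot C = \frac12$, while $\mu(E) = d+\frac12$. Thus Theorem \ref{theo:main} is sharp here. On the other hand $\operatorname{codim} E = d+1$, so \eqref{eq:IW} fails. For $d=1$ this is Francia's flipping contraction.
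\end{exam}

\end{document}
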